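\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newtheorem{T}{Theorem}[section]
\newtheorem{TP}[T]{Proposition}
\newtheorem{TL}[T]{Lemma}
\newtheorem{TC}[T]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{TD}[T]{Definition}
\newtheorem{TR}[T]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Uniqueness of gravitational instantons with torus actions}
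\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a toric gravitational instanton with an ALE, ALF or AF end is determined by its torus action and its asymptotic geometry, unless it is a Gibbons--Hawking metric. In particular, the AF instantons of Li and Sun are unique, as they conjectured. The derivative of the harmonic map describing an instanton solves a covariant form of Joyce's equation and obeys a Schwarz lemma. We use this to show that a renormalized energy is a concave function of the positions of the fixed points.
\end{abstract}

\section{Introduction}
A \emph{gravitational instanton} is a complete Ricci-flat 4-manifold whose curvature decays at infinity, and it is \emph{toric} if a 2-torus acts on it effectively by isometries. The orbit space of a simply-connected toric instanton is a half-plane. The fixed points divide its boundary into intervals, called \emph{rods}, and each rod is labelled by a generator of its stabilizer. These \emph{rod vectors} describe the manifold and the action, whereas the \emph{lengths} of the rods are invariants of the metric.

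For example, let $z_0<\dots<z_n$ be points on a line in $\R^3$, let $r_i$ be the distance from $z_i$, and put $V=c+\sum 1/2r_i$ with $c\geq0$. If $dA=*dV$, then
$$V g_{\R^3}+V^{-1}(dt+A)^2$$
is a toric instanton. These hyperk\"ahler metrics are due to Gibbons and Hawking \cite{GH}. Their rod lengths $z_j-z_{j-1}$ can be chosen freely.

The Euclidean black hole uniqueness conjecture \cite{Lap} asserted that the only non-flat asymptotically flat (AF) instantons are the Kerr metrics. It was disproved by Chen and Teo \cite{CT}. Li and Sun \cite{LS} then constructed toric AF instantons on a sequence of manifolds $X_n$ with unbounded second Betti number, and conjectured that they are unique. The uniqueness theorem of Kunduri and Lucietti \cite{KL} does not decide this, because it takes the rod lengths as part of the data. The Hermitian case is covered by the classification of Biquard and Gauduchon \cite{BG}. Recently Andersson, Dahl and Nilsson \cite{ADN} classified the toric instantons with four fixed points, and so proved the conjecture for $X_3$. Our first theorem allows any number of fixed points, any rod vectors, and also ends that are asymptotically locally Euclidean (ALE) or asymptotically locally flat (ALF). Precise definitions are given in Subsection \ref{sub:rods}.

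\begin{TheoremA}
Let $g^0$ and $g^1$ be toric gravitational instantons with the same rod vectors and the same ALE, ALF or AF model at infinity. If $g^0$ is not a Gibbons--Hawking metric, then there is a torus equivariant isometry between $g^0$ and $g^1$, after rescaling $g^0$ in the ALE case.
\end{TheoremA}

\begin{TC}\label{cor:AF}
A toric AF instanton with a fixed point is determined, up to scale, by its rod vectors and its twist at infinity. In particular, the uniqueness conjecture of Li and Sun holds for every $X_n$.
\end{TC}

It is natural to allow a cone angle $2\pi e^{\sigma_j}$ along each finite rod, since the lengths $\ell_j$ can then be prescribed \cite{KL,LS}. For four fixed points, uniqueness is deduced in \cite{ADN} from the fact that the cone errors form the gradient of a strictly convex function of the lengths. We owe to that paper the idea of looking for such a property. Theorem A follows from the next theorem.

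\begin{TheoremB}
Let $g^0$ and $g^1$ be conical toric Ricci-flat metrics with the same rod vectors and the same model at infinity. Then
$$\sum_{j=1}^n(\sigma_j^1-\sigma_j^0)(\ell_j^1-\ell_j^0)\leq0.$$
If equality holds and $g^0$ is not a Gibbons--Hawking metric, then either $\ell^1=\ell^0$, or the model is ALE and $\ell^1$ is a multiple of $\ell^0$.
\end{TheoremB}

There is a parallel with Wright's classification of toric anti-self-dual orbifolds \cite{W}. He encodes the conformal structure by a meromorphic function on a twistor line, whose zeros and poles lie on the equator and record the fixed points. Its derivative at a point where the torus orbits are tangent to the line is a solution $Q+iP$ of Joyce's equation \cite{J}, and the geometry is recovered from $P$ and $Q$. A Ricci-flat metric has no twistor space in general, but it still has a pair $(P,Q)$, which now solves a covariant form of Joyce's equation. When the metric is diagonal, Wright's function also survives, and the ordering of its zeros and poles gives a sharp bound on $Q+iP$. We prove this bound in general by the maximum principle. The main new step is to use $(P,Q)$ as the coefficients of a linear elliptic system, whose solutions tell us how to move the fixed points.

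We set up notation in Section \ref{sec:metrics} and treat the diagonal example in Section \ref{sec:example}. The bound is proved in Section \ref{sec:schwarz}. Estimates for the same kind of harmonic map underlie the black hole uniqueness theorems of Han, Khuri, Weinstein and Xiong \cite{HKWX1,HKWX2}, and we claim no priority for that section. In Section \ref{sec:moving} we compute how the energy changes when the fixed points move, and in Section \ref{sec:second} we find motions for which the second variation is negative. Section \ref{sec:concave} turns this into a concavity statement. It uses Weinstein's construction of singular harmonic maps \cite{Wei} and a minimizing property in the spirit of Alaee, Khuri and Kunduri \cite{AKK}. The theorems are deduced in Section \ref{sec:proofs}.

\section{Ricci-flat metrics with torus actions}\label{sec:metrics}
\subsection{The harmonic map}
Let $\HH=\{x=(\rho,z):\rho>0\}$ and $r=|x|$. Norms, gradients and integrals on $\HH$ are Euclidean, while $\dist_\HH$ is the hyperbolic distance. We write $\Delta=\partial_\rho^2+\partial_z^2$. Functions on $\HH$ are also regarded as axisymmetric functions on $\R^3$, where the Laplacian is $\Delta_3=\Delta+\rho^{-1}\partial_\rho$.

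Let $\PP$ be the space of positive symmetric $2\times2$ matrices of determinant one, with the metric $\frac12\tr(\Phi^{-1}d\Phi)^2$ of curvature $-1$. The \emph{tension} of a map $\Phi:\HH\to\PP$ is $\tau(\Phi)=D_\rho\Phi_\rho+D_z\Phi_z+\rho^{-1}\Phi_\rho$, and we call $\Phi$ \emph{harmonic} if this vanishes. The metric
\begin{equation}\label{eq:metric}
g=e^{2\nu}(d\rho^2+dz^2)+\rho\,\Phi_{ab}\,d\phi^ad\phi^b
\end{equation}
on $\HH\times\R^2/2\pi\mathbb Z^2$ is Ricci-flat precisely when $\Phi$ is harmonic and
\begin{equation}\label{eq:nu}
4\nu_\rho=\rho(|\Phi_\rho|^2-|\Phi_z|^2)-\rho^{-1},\qquad 4\nu_z=2\rho\langle\Phi_\rho,\Phi_z\rangle .
\end{equation}
These equations imply $4\Delta\nu=\rho^{-2}-|d\Phi|^2$.

Identify $\PP$ isometrically with the upper half-plane. We call $\Phi$ and $g$ \emph{Gibbons--Hawking} if, for some such identification,
\begin{equation}\label{eq:GH}
\Phi=y+i\rho V,\qquad y_\rho=-\rho V_z,\qquad y_z=\rho V_\rho .
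\end{equation}
Then $V$ is harmonic on $\R^3$ away from the axis, and \eqref{eq:nu} shows that $e^{2\nu}/V$ is constant. So $g$ is locally homothetic to the hyperk\"ahler metric with potential $V$.

We will use three standard consequences of non-positive curvature (see \cite{SY,Wei}). If $\Phi,\Psi$ are maps to $\PP$, $X=\exp_\Phi^{-1}\Psi$ and $f=\dist(\Phi,\Psi)$, then
\begin{gather}
|d\Psi|^2\geq|d\Phi|^2+2\langle d\Phi,DX\rangle,\label{eq:convex}\\
\Delta_3f\geq-|\tau(\Phi)|-|\tau(\Psi)|,\label{eq:sub}\\
\tfrac12\Delta_3f^2\geq(|d\Phi|-|d\Psi|)^2-f\,(|\tau(\Phi)|+|\tau(\Psi)|).\label{eq:sub2}
\end{gather}

\subsection{Rods and ends}\label{sub:rods}
Points $z_0<\dots<z_n$ divide the line $\rho=0$ into open rods $I_0,\dots,I_{n+1}$. The finite rod $I_j=(z_{j-1},z_j)$ has length $\ell_j$. Let $v_0,\dots,v_{n+1}\in\R^2$ be vectors, consecutive ones being independent. The function $b_j(\Phi)=\log(v_j^T\Phi v_j)$ is a Busemann function on $\PP$, so it is convex and has unit gradient. It tends to $-\infty$ along geodesics going to an ideal point, which we denote by $[v_j]$.

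A \emph{model} is a Gibbons--Hawking map $\Phi_\infty$ with $V=c+m/r$, defined for large $r$. It is \emph{ALE} if $c=0$, \emph{AF} if $m=0$, and \emph{ALF} otherwise. An AF model is a geodesic parameterized by $\log\rho$. One of its ends is the axis of rotation and the other is the Killing field of bounded length, which we call the \emph{twist}.

\begin{TD}\label{def:sol}
A Ricci-flat metric \eqref{eq:metric} is a \emph{conical toric metric} with rod vectors $v_j$ and model $\Phi_\infty$ if:
\begin{enumerate}
\item[(i)] $\rho\Phi_\rho=\nabla b_j+O(\rho)$ and $\Phi_z=O(1)$, locally uniformly along $I_j$;
\item[(ii)] near $z_i$, the map $\Phi$ is at bounded distance from $\gamma_i(\arsinh((z-z_i)/\rho))$, where $\gamma_i$ is a unit speed geodesic from $[v_i]$ to $[v_{i+1}]$;
\item[(iii)] $\dist(\Phi,\Phi_\infty)\to0$ as $r\to\infty$;
\item[(iv)] $\sigma_0=\sigma_{n+1}=0$, where $\sigma_j$ is defined below.
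\end{enumerate}
\end{TD}

Put $\beta=b_j(\Phi)-\log\rho$ for $z\in I_j$. By (i) and \eqref{eq:nu}, we have $\rho|d\Phi|^2=\rho^{-1}+O(1)$ along $I_j$, and both $\nabla\beta$ and $\nabla\nu$ are locally bounded there. So $\beta$ and $\nu$ extend continuously to $I_j$. As $\beta_z-2\nu_z=O(\rho)$, the function
$$\sigma_j=\tfrac12\beta-\nu$$
is constant on $I_j$. The cone angle of the circles generated by $v_j$ is $2\pi e^{\sigma_j}$. In horospherical coordinates the metric of $\PP$ is $db_j^2+e^{2b_j}dw^2$, and (i) gives $w=O(|\log\rho|)$. Hence, near each point of $I_j$, the map $\Phi$ is at bounded distance from a geodesic ending at $[v_j]$ and parameterized by $\log\rho$.

By a \emph{toric gravitational instanton} we mean a conical toric metric that extends smoothly to the 4-manifold defined by primitive lattice vectors $v_j$. Then every $\sigma_j$ vanishes. This is the usual class. A simply-connected toric instanton with one of the above ends has global coordinates \eqref{eq:metric} in which (iii) holds \cite{KL,LS}. Condition (i) holds because $\beta$ and $w$ are smooth functions of $(\rho^2,z)$, and (ii) holds because the metric is uniformly comparable to that of $\R^4$ near a fixed point. The same local arguments apply to the metrics with cone angles constructed in \cite{LS}.

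\subsection{Joyce's equation}
Given a map $\Phi$, we put
$$P=\rho\Phi_z,\qquad Q=-\rho\Phi_\rho,\qquad \xi=\rho\,d\Phi .$$
When $\Phi$ is harmonic,
\begin{equation}\label{eq:joyce}
D_zP=D_\rho Q,\qquad D_\rho P+D_zQ=\rho^{-1}P .
\end{equation}
These are the equations of \cite{J,W}, with covariant derivatives in place of ordinary ones.

An orientation makes $T\PP$ a complex line bundle, and we define $a_\pm=Q\pm iP$. Reversing the orientation interchanges $|a_+|$ and $|a_-|$. If $\mu_1\geq\mu_2\geq0$ are the singular values of the linear map $\xi$, then $|a_\pm|^2=\mu_1^2+\mu_2^2\pm2\det\xi$. Thus
$$N:=\max(|a_+|,|a_-|)=\mu_1+\mu_2 .$$
If $N\leq1$, then $|\xi|\leq1$ and $\Phi$ is 1-Lipschitz for $\dist_\HH$. For the map \eqref{eq:GH} we have $a_+=-i$ in the standard frame of the upper half-plane. For a model, moreover, $|a_-|\leq1$ when $m\geq0$.

\section{An example}\label{sec:example}
This section illustrates the bound $N\leq1$, and is not used later. Let $n$ be even, and let $\Phi=\operatorname{diag}(e^\varphi,e^{-\varphi})$ with
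$$\varphi=\sum_{j=0}^n(-1)^j\arsinh\frac{z-z_j}{\rho}.$$
Then $P$ and $Q$ are real functions, and
$$Q+iP=\sum_{j=0}^n(-1)^jw_j,\qquad w_j=\frac{z-z_j+i\rho}{|z-z_j+i\rho|}.$$
The $w_j$ are Joyce's elementary solutions, and $0<\arg w_0<\dots<\arg w_n<\pi$. As in \cite{W}, consider the meromorphic function
$$\psi(t)=\prod_{j=0}^n\Big(\frac{w_j+t}{w_j-t}\Big)^{(-1)^j}.$$
It satisfies $\psi(0)=1$ and $\psi'(0)=2(Q-iP)$. It is imaginary on the unit circle, where its zeros and poles alternate. Therefore it maps the disc to the right half-plane, and the classical Schwarz lemma gives $|Q+iP|\leq1$.

\section{A Schwarz lemma}\label{sec:schwarz}
\subsection{The maximum principle}
Throughout this section $\Phi$ is harmonic. We write $\partial=\partial_\rho-i\partial_z$ and $\D=D_\rho-iD_z$.

\begin{TL}\label{lem:identity}
Where $a_+\neq0$, the functions $u=\log|a_+|$ and $q=a_-/a_+$ satisfy
\begin{equation}\label{eq:u}
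\Delta u-\frac{\re(q\,\partial u)}{\rho}=\frac{(|a_+|^2-1)(1-|q|^2)}{4\rho^2}.
\end{equation}
\end{TL}
\begin{proof}
Equation \eqref{eq:joyce} and the curvature of $\PP$ give
$$\bar\D a_+=\frac{a_+-a_-}{2\rho},\qquad \D a_-=\frac{a_--a_+}{2\rho},\qquad [D_\rho,D_z]=i\,\frac{|a_+|^2-|a_-|^2}{4\rho^2}.$$
Put $k=\bar\D a_+/a_+=(1-q)/2\rho$. Computing in the unit frame $a_+/|a_+|$, we find
$$\frac{\D a_+}{a_+}=2\partial u-\bar k,\qquad \Delta u=\re\partial k+\frac{|a_+|^2(1-|q|^2)}{4\rho^2}.$$
The first identity gives $\partial q=(q-1)/2\rho-q(2\partial u-\bar k)$. Hence $\partial k=(|q|^2-1)/4\rho^2+q\,\partial u/\rho$, and the second identity becomes \eqref{eq:u}.
\end{proof}

\begin{TL}\label{lem:strong}
Suppose that $N$ attains a maximum $\Lambda\geq1$ in $\HH$. If $\Lambda>1$, then $|a_+|\equiv|a_-|\equiv\Lambda$. If $\Lambda=1$, then $\Phi$ is Gibbons--Hawking.
\end{TL}
\begin{proof}
We may assume that $|a_+(x_0)|=\Lambda$. Put $w=\log\Lambda-u\geq0$. Near $x_0$ the right side of \eqref{eq:u} is at least $-Cw$. Indeed, if $\Lambda>1$ then $|a_+|>1$ and $1-|q|^2\geq1-e^{2w}$, while if $\Lambda=1$ then $0\leq1-|a_+|^2\leq2w$. The strong maximum principle shows that $w$ vanishes near $x_0$. By connectedness $|a_+|\equiv\Lambda$. If $\Lambda>1$, then \eqref{eq:u} gives $|q|\equiv1$.

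Suppose that $\Lambda=1$. Choose upper half-plane coordinates $y+ih$ on $\PP$ such that $a_+(x_0)=-i$ in the frame $h\partial_y$. In this frame $D=d+i\,dy/h$, and the equation for $\bar\D a_+$ reads
$$\bar\partial a_+=\frac{(a_++i)(1+ia_-)}{2\rho}.$$
Since $|a_+|=1$, we have $|da_+|=|\bar\partial a_+|\leq|a_++i|/\rho$. Gronwall's inequality gives $a_+\equiv-i$. With $h=\rho V$, this is \eqref{eq:GH}.
\end{proof}

\subsection{The bound}
We call $\Phi$ \emph{coarsely short} if every point of the ideal boundary $\R\cup\{\infty\}$ of $\HH$ has a neighbourhood on which
\begin{equation}\label{eq:short}
\dist(\Phi(x),\Phi(x'))\leq\dist_\HH(x,x')+C
\end{equation}
for some constant $C$.

\begin{TP}\label{prop:schwarz}
A coarsely short harmonic map satisfies $N\leq1$. Moreover, $N<1$ everywhere unless the map is Gibbons--Hawking.
\end{TP}
\begin{proof}
By compactness, the images of hyperbolic balls of radius one have uniformly bounded diameter. Cheng's gradient estimate \cite{Ch}, applied on balls of radius $\rho/2$ in $\R^3$, shows that $\Lambda=\sup N$ is finite. Suppose that $\Lambda>1$, and choose $x_l=(\rho_l,z_l')$ with $N(x_l)\to\Lambda$. By Lemma \ref{lem:strong}, we may assume that $x_l$ converges to an ideal point.

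The maps $x\mapsto\Phi(\rho_lx+(0,z_l'))$ are harmonic. After composing them with isometries of $\PP$, a subsequence converges smoothly on compact sets. The limit $\hat\Phi$ satisfies \eqref{eq:short} on all of $\HH$, and its function $N$ attains the maximum $\Lambda$. So $|a_+|\equiv|a_-|\equiv\Lambda$ for $\hat\Phi$, and $d\hat\Phi$ has rank one everywhere.

Locally we can write $\hat\Phi=\gamma\circ\varphi$ with $\gamma$ a unit speed curve. The normal component of the tension shows that $\gamma$ is a geodesic. Hence this description holds globally, with $\rho|\nabla\varphi|=\Lambda$. A gradient line of $\varphi$ of hyperbolic length $L$ is mapped to a geodesic segment of length $\Lambda L$. Thus $\Lambda L\leq L+C$ for every $L$, which is absurd. The last statement follows from Lemma \ref{lem:strong}.
\end{proof}

\begin{TC}\label{cor:short}
Proposition \ref{prop:schwarz} applies to every conical toric metric.
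\end{TC}
\begin{proof}
The functions $\log\rho$ and $\arsinh((z-z_i)/\rho)$ have unit hyperbolic gradient, so \eqref{eq:short} holds near every finite boundary point. At infinity it is enough, by (iii), to verify \eqref{eq:short} for the model. An ALE model is a geodesic parameterized by $\arsinh(z/\rho)$.

In the other cases $y$ is bounded and $V\to c>0$. Put $\Gamma_\pm(\rho)=y_\pm+i\rho$, where $y_\pm$ are the values of $y$ on the two halves of the axis. As $y-y_\pm=O(\rho^2/r^2)$ for $\pm z\geq0$, the model is at bounded distance from $\Gamma_\pm(\rho)$ there. Now $\dist(\Gamma_+(\rho),\Gamma_-(\rho'))$ is at most $|\log(\rho/\rho')|+C$ if $\max(\rho,\rho')\geq1$, and at most $-\log(\rho\rho')+C$ otherwise. In the latter case the two points of $\HH$ satisfy $|z-z'|\geq1$, so their distance is at least $-\log(\rho\rho')$.
\end{proof}

\section{Moving the fixed points}\label{sec:moving}
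\subsection{Vector fields}
We write a vector field on $\HH$ as $Y=\rho\kappa\,\partial_\rho+\zeta\,\partial_z$. Its derivative is
$$dY=\kappa\,\mathrm{Id}+\rho B(Y),$$
where $B(Y)$ is the matrix whose rows are the 1-forms $d\kappa$ and $\rho^{-1}(d\zeta-\kappa\,dz)$. Let $\Y$ be the space of smooth, compactly supported fields on the closed half-plane such that, for small $\rho$, we have $\zeta=\zeta(z)$ and $\kappa=\zeta'(z)$, with $\zeta'=0$ near each $z_i$. For such fields $B(Y)$ is bounded. Since $d\kappa\wedge(d\zeta-\kappa\,dz)$ is the differential of $\kappa\,d\zeta-\frac12\kappa^2dz$, Stokes' theorem gives
\begin{equation}\label{eq:null}
\int_\HH\rho\det B(Y)=-\frac12\int_\R\zeta'^2\,dz .
\end{equation}
The fields with compact support in the open half-plane form a subspace $\Y_0\subset\Y$.

\subsection{The renormalized energy}
Let $\Psi$ be a locally Lipschitz map, with $\xi=\rho\,d\Psi$ bounded on bounded sets, that satisfies condition (i) for some rods. We define
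$$\E_{R,\epsilon}(\Psi)=\int_{\{r<R,\ \rho>\epsilon\}}\rho|d\Psi|^2+2\sum_j\int_{\{r<R,\ \rho=\epsilon,\ z\in I_j\}}b_j(\Psi)\,dz .$$
If $Y\in\Y$ and $T_t=\mathrm{id}+tY$ is a diffeomorphism, then $\Psi\circ T_t^{-1}$ is a map of the same kind, with rods $T_t(I_j)$. The quadratic form that governs its energy is
\begin{equation}\label{eq:I}
\I(\Psi,Y)=\int_\HH\rho\big(|\xi B|^2+(1-|\xi|^2)\det B\big),\qquad B=B(Y).
\end{equation}

\begin{TL}\label{lem:expand}
If $Y$ is supported in $\{r<R\}$, then
$$\lim_{\epsilon\to0}\big(\E_{R,\epsilon}(\Psi\circ T_t^{-1})-\E_{R,\epsilon}(\Psi)\big)=t\,L(\Psi,Y)+t^2\,\I(\Psi,Y)+\mathcal R,$$
where $L$ does not depend on $t$, and $|\mathcal R|\leq C|t|^3\big(1+\int_{\supp Y}\rho|\xi|^2\big)$ for $|t|\leq1$. The constant depends only on bounds for $Y$ and on positive lower bounds for $1+t\kappa$ and $\det dT_t$.
\end{TL}
\begin{proof}
Put $\lambda=1+t\kappa$ and $K=t\rho B/\lambda$, so that $dT_t=\lambda(\mathrm{Id}+K)$, and put $\delta=\det(\mathrm{Id}+K)$. The pull-back by $T_t$ of the energy density of $\Psi\circ T_t^{-1}$ is $\rho\lambda\delta\,|d\Psi(\mathrm{Id}+K)^{-1}|^2$. Since $\delta(\mathrm{Id}+K)^{-1}=\delta-(K+\det K)$, this equals
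$$\rho\lambda\Big(|d\Psi|^2(1+\tr K-\det K)-2\langle d\Psi,d\Psi K\rangle+\delta^{-1}|d\Psi(K+\det K)|^2\Big).$$
It can be written as
$$\rho|d\Psi|^2+t\,e_1+t^2\rho\big(|\xi B|^2-|\xi|^2\det B\big)+O(|t|^3\rho|\xi|^2),$$
where
$$e_1=\kappa\rho|d\Psi|^2+\rho^2\big(|d\Psi|^2\tr B-2\langle d\Psi,d\Psi B\rangle\big).$$
Near the boundary, $e_1=\zeta'(z)/\rho+O(1)$. Since $\int\zeta'dz=0$, the integral of $e_1$ over $\{\rho>\epsilon\}$ converges as $\epsilon\to0$.

It remains to account for the cut-off. The line $\rho=\epsilon$ pulls back to the curve $\rho=\epsilon/\lambda(z)$. This differs from the line only over the support of $\zeta'$, where (i) holds uniformly. Between the two the density is $\lambda/\rho+O(1)$, which contributes $\int\lambda\log\lambda\,dz+o(1)$. The boundary term changes by
$$2\int\big(\lambda(\log\epsilon-\log\lambda+\beta)-(\log\epsilon+\beta)\big)dz+o(1)=2t\int\beta\zeta'dz-2\int\lambda\log\lambda\,dz+o(1).$$
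Finally, $-\int\lambda\log\lambda\,dz=t^2\int\rho\det B+O(|t|^3)$ by \eqref{eq:null}. This proves the lemma, with
\begin{equation}\label{eq:L}
L(\Psi,Y)=\lim_{\epsilon\to0}\int_{\rho>\epsilon}e_1+2\int_\R\beta\zeta'\,dz .\qedhere
\end{equation}
\end{proof}

\begin{TL}\label{lem:first}
For a conical toric metric, $L(\Phi,Y)=4\sum_{j=1}^n\sigma_j\big(\zeta(z_j)-\zeta(z_{j-1})\big)$.
\end{TL}
\begin{proof}
By \eqref{eq:nu} and the formula for $\Delta\nu$,
\begin{align*}
e_1&=\kappa(\rho^{-1}-4\rho\Delta\nu)+(4\nu_\rho+\rho^{-1})(\zeta_z-\kappa-\rho\kappa_\rho)-4\nu_z(\rho\kappa_z+\zeta_\rho)\\
&=\rho^{-1}\zeta_z-\kappa_\rho-4\operatorname{div}(\rho\kappa\nabla\nu)+4(\nu_\rho\zeta_z-\nu_z\zeta_\rho).
\end{align*}
Integrate over $\{\rho>\epsilon\}$. The first two terms give zero, the third gives $O(\epsilon)$, and the last tends to $-4\int\nu\zeta'dz$. So $L=\int(2\beta-4\nu)\zeta'dz$, and the result follows from (iv).
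\end{proof}

\section{The second variation}\label{sec:second}
A field $Y$ moves the fixed points only through its boundary values, so we are free to change it by an element of $\Y_0$. In this section we use that freedom to make $\I$ negative.

\subsection{A Hodge decomposition}
Let $\mathcal L$ be the space of matrix fields $B$ on $\HH$ with $\int\rho|B|^2<\infty$. We write $\alpha$ and $\theta$ for the rows of $B$, viewed as 1-forms. Define the symmetric bilinear form
$$\omega(B,B')=-\frac12\int\rho\,(\alpha\wedge\theta'+\alpha'\wedge\theta),\qquad\text{so that}\qquad\omega(B,B)=-\int\rho\det B .$$
Let $\ZZ_0\subset\mathcal L$ be the closure of $B(\Y_0)$, and let $\ZZ$ be its annihilator under $\omega$. Integrating by parts, we see that $B\in\ZZ$ if and only if
$$d\alpha=0,\qquad d(\rho\theta)=-\alpha\wedge dz$$
as distributions. This says that $B=B(Y)$ for a field $Y$ of class $H^1_{loc}$. In particular, $\ZZ$ contains both $B(\Y)$ and $\ZZ_0$.

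Let $\Gamma$ be a bounded field of positive symmetric matrices of determinant one. We give $\mathcal L$ the equivalent inner product $(B,B')=\int\rho\tr(B^T\Gamma B')$ and define
$$\star B=-\Gamma^{-1}\cof B,$$
where $\cof B$ is the matrix of cofactors. Then $\star^2=1$ and $(B,\star B')=2\omega(B,B')$, so $\star$ is an orthogonal involution.

\begin{TL}\label{lem:hodge}
Every coset of $\ZZ_0$ in $\ZZ$ contains a field $B$ with $\star B=B$.
\end{TL}
\begin{proof}
We have $\ZZ=(\star\ZZ_0)^\perp$. So $\ZZ=\ZZ_0\oplus\W$, where $\W=(\ZZ_0+\star\ZZ_0)^\perp$ is preserved by $\star$. Write $\W=\W^+\oplus\W^-$ for the eigenspaces. The form $\omega$ descends to $\ZZ/\ZZ_0$, and it is positive definite on $\W^+$ and negative definite on $\W^-$. Thus $\W^-=0$ if and only if $\omega\geq0$ on $\ZZ$. The latter condition does not involve $\Gamma$, so it suffices to show that $\W^-=0$ when $\Gamma=\mathrm{Id}$.

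In that case an element $B(Y)$ of $\W^-$ is a conformal matrix at each point, and hence so is $dY$. Therefore $\rho\kappa+i\zeta$ is a holomorphic function of $\rho+iz$. The function $p=\rho\kappa_z$ is then harmonic in the plane sense, and $\int p^2/\rho<\infty$. By interior estimates, $p$ and its derivatives are square integrable on each strip $\rho_1\leq\rho\leq\rho_2$ in $\HH$. So $E(\rho)=\int p^2dz$ is finite and $E''=2\int|\nabla p|^2dz\geq0$. As $\int E\,d\rho/\rho<\infty$, the convex function $E$ has lower limit zero at both $0$ and $\infty$. Hence $p=0$. Then $d\kappa$ does not depend on $z$, so it vanishes by square integrability. A conformal matrix with a zero row is zero.
\end{proof}

\subsection{Choosing the vector field}
We now take $\Gamma$ to be a regularization of the metric induced by $\Phi$. This is where the Schwarz lemma is used.

\begin{TP}\label{prop:negative}
Suppose that $\Phi$ satisfies $N\leq1$. For every $Y^*\in\Y$ and $\eta>0$, there exists $Y\in Y^*+\Y_0$ with
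$$\I(\Phi,Y)+\frac1{50}\int\rho(1-N)^2|B(Y)|^2\leq\eta .$$
\end{TP}
\begin{proof}
Fix $\epsilon\in(0,\frac12)$ and put
$$e=\epsilon+\frac{1-N}8,\qquad S=\xi^T\xi+e^2\,\mathrm{Id},\qquad\Gamma=\frac{S}{\sqrt{\det S}}.$$
The eigenvalues of $\Gamma$ lie between $e/\sqrt2$ and $\sqrt2/e$, so $\Gamma$ is bounded. Let $B\in B(Y^*)+\ZZ_0$ be given by Lemma \ref{lem:hodge}. The equation $\star B=B$ says that $\Gamma^{1/2}B$ is anti-conformal. Hence
$$\det B\leq0,\qquad BB^T=|\det B|\,\Gamma^{-1}.$$
It follows that $|\xi B|^2\leq|\det B|\tr(S\Gamma^{-1})$, where
$$\tr(S\Gamma^{-1})=2\sqrt{\det S}\leq2(\mu_1+e)(\mu_2+e)\leq2\mu_1\mu_2+4e .$$
Since $|\xi|^2+2\mu_1\mu_2=N^2\leq N$, we obtain
$$|\xi B|^2+(1-|\xi|^2)\det B\leq(N^2-1+4e)|\det B|\leq\Big(4\epsilon-\frac{1-N}2\Big)|\det B| .$$
Also $|B|^2=|\det B|\tr\Gamma^{-1}$, which gives $\frac12(1-N)|\det B|\geq\frac1{50}(1-N)^2|B|^2$.

Therefore the expression in the statement, evaluated on $B$, is at most
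$$4\epsilon\int\rho|\det B|=4\epsilon\,\omega(B,B)=4\epsilon\,\omega(B(Y^*),B(Y^*)).$$
We choose $\epsilon$ so that this is less than $\eta$. The expression is continuous on $\mathcal L$, because $\xi$ is bounded. So we may replace $B$ by a nearby element of $B(Y^*+\Y_0)$.
\end{proof}

\begin{TP}\label{prop:strict}
Let $\Phi$ come from a conical toric metric that is not Gibbons--Hawking, and let $Y^*\in\Y$ have boundary values $\delta_i=\zeta(z_i)$. Suppose that $\I(\Phi,Y)\geq0$ for all $Y\in Y^*+\Y_0$. Then $\delta_i=c_1+c_2z_i$ for some constants $c_1,c_2$, and $c_2=0$ unless the model is ALE.
\end{TP}
\begin{proof}
By Corollary \ref{cor:short}, $N<1$ everywhere. Proposition \ref{prop:negative} therefore gives $Y_l\in Y^*+\Y_0$ with $\I(\Phi,Y_l)\to0$ and $B(Y_l)\to0$ in $L^2_{loc}(\HH)$. The parallelogram law and the hypothesis imply
$$\I(\Phi,Y_l-Y_{l'})\leq2\I(\Phi,Y_l)+2\I(\Phi,Y_{l'})\to0 .$$

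For $Y\in\Y_0$, Lemma \ref{lem:expand} shows that $\I(\Phi,Y)$ is half the second derivative of the energy along a compactly supported variation of $\Phi$, with variation field $-d\Phi(Y)$. As $\Phi$ is harmonic and $\PP$ is negatively curved, $\I(\Phi,Y)\geq\int\rho|D(d\Phi(Y))|^2$. By the Sobolev inequality on $\R^3$, the sequence $d\Phi(Y_l-Y^*)$ converges in $L^6(\R^3)$.

The kernel of $B$ is spanned by $\partial_z$ and the dilation $\mathbf x=\rho\partial_\rho+z\partial_z$. By the Poincar\'e inequality, $Y_l$ differs from an element of this kernel by a field tending to zero in $L^2_{loc}(\HH)$. The span of $\Phi_z$ and $d\Phi(\mathbf x)$ is finite-dimensional, hence closed. So there are constants with
\begin{equation}\label{eq:L6}
d\Phi(c_1\partial_z+c_2\mathbf x-Y^*)\in L^6(\R^3).
\end{equation}

Near $z_i$, in a cone $|z-z_i|\leq k\rho$, this field equals $(c_1+c_2z_i-\delta_i)\Phi_z+O(1)$, because $|d\Phi|\leq1/\rho$. If $k$ is large, then (ii) gives $\int|\Phi_z|\,dz\geq1$ across the cone for all small $\rho$. By H\"older's inequality $\int|\Phi_z|^6dz\geq(2k\rho)^{-5}$, so $\Phi_z$ is not in $L^6$ on the cone. Thus $\delta_i=c_1+c_2z_i$.

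Suppose that $c_2\neq0$ and that the model is not ALE. Translating $z$, we may take $c_1=0$. In the sector $|z|\leq\rho$, condition (iii) gives $\dist(\Phi(x),\Phi(2x))\to\log2$ as $r\to\infty$. So the average of $|d\Phi(\mathbf x)|$ over each distant radial segment from $x$ to $2x$ is bounded below. This contradicts \eqref{eq:L6}.
\end{proof}

\section{Concavity}\label{sec:concave}
\subsection{Interpolating between two metrics}
Let $\Phi^0$ and $\Phi^1$ come from conical toric metrics with the same rod vectors and model, and put $\delta_i=z_i^1-z_i^0$. Choose a compactly supported function $\zeta(z)$, with $\zeta'>-1$, that equals $\delta_i$ near $z_i^0$. Define
$$Y^*=\rho\chi_0(\rho)\zeta'(z)\,\partial_\rho+\chi(\rho)\zeta(z)\,\partial_z .$$
Here $\chi_0$ and $\chi$ are cut-off functions with values in $[0,1]$, such that $\chi_0=1$ near zero, $\chi=1$ near the support of $\chi_0$, and $|\rho\chi_0'|$ is small. For $s\in[0,1]$ the derivative of $F_s=\mathrm{id}+sY^*$ is triangular at each point, with positive diagonal entries. So $F_s$ is a diffeomorphism of the closed half-plane. We put
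$$\Psi_s=\Phi^0\circ F_s^{-1},\qquad Y_s=Y^*\circ F_s^{-1}.$$
Then $Y_s$ belongs to the space $\Y$ for the rods of $\Psi_s$, and $F_{s+t}=(\mathrm{id}+tY_s)\circ F_s$.

We call a locally Lipschitz map \emph{admissible at $s$} if it equals $\Psi_s$ outside a compact subset of $\HH$. For such a map, Lemma \ref{lem:expand} shows that
$$\E(\Psi)=\lim_{\epsilon\to0}\big(\E_{R,\epsilon}(\Psi)-\E_{R,\epsilon}(\Phi^0)\big)$$
exists and is independent of $R$, when $R$ is large. Let $M(s)$ be the infimum of $\E$ over the maps admissible at $s$. By \eqref{eq:convex}, $M(0)=\E(\Phi^0)=0$.

\begin{TL}\label{Lemma: minimizer}
The function $M$ is bounded. For each $s$ there are admissible maps $\Phi_{s,l}$, with $\E(\Phi_{s,l})\to M(s)$, that converge in $C^1_{loc}(\HH)$ to a harmonic map $\Phi_s$ with $N\leq1$. Moreover, for each $R$ and all $\eta\leq R$,
\begin{equation}\label{eq:uniform}
\int_{\{r<R,\ \rho<\eta\}}\rho^3|d\Phi_{s,l}|^2\leq C\eta^2,
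\end{equation}
with $C$ independent of $s$, $l$ and $\eta$.
\end{TL}
\begin{proof}
We have $|d\Phi^0|\leq1/\rho$, and so $|Dd\Phi^0|\leq C/\rho^2$ by interior estimates. Near the boundary, $F_s^{-1}$ has the form $(\rho h'(z),h(z))$, so its derivative is $h'\,\mathrm{Id}+O(\rho)$. The chain rule now gives $|\tau(\Psi_s)|\leq C/\rho$. The tension vanishes outside a fixed bounded set, and $1/\rho$ is locally in $L^{7/4}(\R^3)$. Hence there is a bounded function $u\geq0$ on $\R^3$, a Newtonian potential, with $-\Delta_3u\geq|\tau(\Psi_s)|$ for all $s$.

Exhaust $\HH$ by smooth closed discs $\Omega_l$. Let $\Phi_{s,l}$ be harmonic on $\Omega_l$ and equal to $\Psi_s$ elsewhere. It exists by Hamilton's theorem \cite{Ha}, applied on the corresponding solid torus in $\R^3$, and it is axisymmetric by uniqueness. By \eqref{eq:convex} it minimizes the energy on $\Omega_l$, so $\E(\Phi_{s,l})\to M(s)$.

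By \eqref{eq:sub} and the maximum principle, $f=\dist(\Phi_{s,l},\Psi_s)\leq u$. Inequality \eqref{eq:convex} then gives
$$\E(\Psi_s)\geq\E(\Phi_{s,l})\geq\E(\Psi_s)-2\int\rho|\tau(\Psi_s)|u,$$
so $M$ is bounded. The gradient of $f^2$ vanishes on $\partial\Omega_l$, so integrating \eqref{eq:sub2} gives
$$\int\rho\,(|d\Phi_{s,l}|-|d\Psi_s|)^2\leq\int\rho|\tau(\Psi_s)|u\leq C .$$
Together with $|d\Psi_s|\leq C/\rho$, this implies \eqref{eq:uniform}.

Since $f\leq u$, interior estimates give a subsequence converging to a harmonic map $\Phi_s$ at bounded distance from $\Psi_s$. The diffeomorphism $F_s$ is bi-Lipschitz for the Euclidean metric and changes $\rho$ by a bounded factor. The formula
$$\cosh\dist_\HH(x,x')=1+\frac{|x-x'|^2}{2\rho\rho'}$$
shows that it changes hyperbolic distances by a bounded amount. As $\Phi^0$ is 1-Lipschitz, $\Phi_s$ is coarsely short, and Proposition \ref{prop:schwarz} applies.
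\end{proof}

\begin{TP}\label{prop:concave}
The function $M$ is concave on $[0,1]$.
\end{TP}
\begin{proof}
Let $Y\in Y_s+\Y_0$. If $\mathrm{id}+tY$ is a diffeomorphism, then it carries maps admissible at $s$ to maps admissible at $s+t$. We apply Lemma \ref{lem:expand} to $\Phi_{s,l}$, for $t$ and for $-t$, and add the results. The linear terms cancel. By \eqref{eq:uniform}, the remainders are uniformly bounded and $\I(\Phi_{s,l},Y)\to\I(\Phi_s,Y)$. Thus
\begin{equation}\label{eq:difference}
M(s+t)+M(s-t)-2M(s)\leq2t^2\,\I(\Phi_s,Y)+C|t|^3 .
\end{equation}

For $Y=Y_s$ this holds whenever $s\pm t\in[0,1]$, and the right side is at most $C't^2$ with $C'$ independent of $s$. So $M(s)-C's^2/2$ is bounded and midpoint concave, and hence concave. In particular, $M$ is lower semicontinuous on $[0,1]$.

For general $Y$, inequality \eqref{eq:difference} holds for small $t$. By Proposition \ref{prop:negative},
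$$\limsup_{t\to0}\ t^{-2}\big(M(s+t)+M(s-t)-2M(s)\big)\leq0$$
at every $s\in(0,1)$. Consequently, if $\epsilon>0$ and $A$ is affine, then $M(s)-\epsilon s^2-A(s)$ has no interior local minimum. On any closed subinterval it therefore attains its minimum at an endpoint. Letting $\epsilon\to0$ proves concavity.
\end{proof}

\subsection{Reversing the interpolation}
Let $\widetilde M$ be the function obtained by the same construction with the roles of $\Phi^0$ and $\Phi^1$ interchanged.

\begin{TL}\label{lem:sum}
We have $M(1)+\widetilde M(1)\geq0$.
\end{TL}
\begin{proof}
Let $\Psi$ be admissible at $1$. It has the same rods as $\Phi^1$, and $F_1$ is a translation near each fixed point. By (i) and (ii), the field $X=\exp_{\Phi^1}^{-1}\Psi$ is bounded on bounded sets. Take $R$ so large that $\Psi=\Phi^0$ for $r\geq R$.

We multiply \eqref{eq:convex} by $\rho$ and integrate by parts over $\{r<R,\ \rho>\epsilon\}$. Convexity of $b_j$ gives $b_j(\Psi)-b_j(\Phi^1)\geq\langle\nabla b_j,X\rangle$. So
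$$\E_{R,\epsilon}(\Psi)-\E_{R,\epsilon}(\Phi^1)\geq2\int_{r=R,\ \rho>\epsilon}\rho\langle\partial_r\Phi^1,X\rangle+2\sum_j\int_{\rho=\epsilon,\ z\in I_j,\ r<R}\langle\nabla b_j-\rho\Phi^1_\rho,X\rangle\,dz .$$
In the last term the integrand is bounded, and it tends to zero pointwise by (i). Hence this term tends to zero with $\epsilon$.

There is a similar inequality for a map $\widetilde\Psi$ that is admissible at $1$ in the reversed construction. We add the two and let $\epsilon\to0$. With $f=\dist(\Phi^0,\Phi^1)$ and polar angle $\vartheta$, the first variation of distance gives
$$\E(\Psi)+\widetilde\E(\widetilde\Psi)\geq-\int_{r=R}\rho\,\partial_r(f^2)=-R^2\frac{d}{dR}\int_0^\pi f(R,\vartheta)^2\sin\vartheta\,d\vartheta .$$
The last integral is non-negative, and it tends to zero by (iii). So its derivative is non-positive for some arbitrarily large $R$.
\end{proof}

\section{The proof of Theorems A and B}\label{sec:proofs}
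\subsection{The proof of Theorem B}
By Lemmas \ref{lem:expand} and \ref{lem:first}, for any $Y\in Y^*+\Y_0$ and small $t>0$,
\begin{equation}\label{eq:start}
M(t)\leq tL^0+t^2\,\I(\Phi^0,Y)+O(t^3),\qquad L^0=4\sum_{j=1}^n\sigma_j^0(\ell_j^1-\ell_j^0).
\end{equation}
Since $M$ is concave and $M(0)=0$, we have $M(1)\leq M(t)/t$. Therefore $M(1)\leq L^0$. In the same way, $\widetilde M(1)\leq L^1=4\sum\sigma_j^1(\ell_j^0-\ell_j^1)$. Lemma \ref{lem:sum} gives $L^0+L^1\geq0$, which is the required inequality.

If equality holds, then $M(1)=L^0$, and so $M(t)\geq tL^0$. By \eqref{eq:start}, $\I(\Phi^0,Y)\geq0$ for every $Y\in Y^*+\Y_0$. When $g^0$ is not Gibbons--Hawking, Proposition \ref{prop:strict} gives $z_i^1-z_i^0=c_1+c_2z_i^0$. Thus $\ell^1=(1+c_2)\ell^0$, with $c_2=0$ unless the model is ALE. This proves Theorem B.

\subsection{The proof of Theorem A}
For instantons all the $\sigma_j$ vanish, so equality holds in Theorem B. Replacing $g^0$ by $kg^0$ replaces $\Phi^0(x)$ by $\Phi^0(x/k)$. This multiplies the rod lengths by $k$ and preserves an ALE model. Translating $z$ preserves (iii). We may therefore assume that $z_i^0=z_i^1$ for every $i$.

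The rest of the argument is the known one \cite{Wei,KL}. By (i)--(iii), the function $f=\dist(\Phi^0,\Phi^1)$ is bounded and tends to zero at infinity. By \eqref{eq:sub} it is subharmonic on $\R^3$ away from the axis. The axis has zero capacity, so the maximum principle gives $f=0$. Equation \eqref{eq:nu} shows that $\nu^0-\nu^1$ is constant, and the constant vanishes by (iv). The metrics agree on the principal orbits, and so they agree on the completion. This proves Theorem A.

\subsection{The AF case}
Two AF models with the same rod vector and twist differ by a shift of the parameter $\log\rho$. So they coincide after one of the metrics is rescaled. To deduce Corollary \ref{cor:AF}, it remains to check that an AF instanton with a fixed point is not Gibbons--Hawking.

In \eqref{eq:GH} the function $V$ is positive and harmonic away from the axis. It is therefore the sum of a constant and the potential of a positive measure on the axis. It follows that $\rho V\to0$ at almost every point of the axis, and that the boundary values of $y$ are monotone in $z$. These boundary values are the ideal points $[v_j]$, and consecutive ones are distinct. Hence $[v_0]\neq[v_{n+1}]$, whereas these points coincide for an AF model. This proves the corollary.

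\begin{TR}
Our results do not decide which sequences of rod vectors occur. In particular, they do not settle the toric case of the conjecture of Bando, Kasue and Nakajima \cite{BKN} that simply-connected Ricci-flat ALE 4-manifolds are hyperk\"ahler. They do show that a toric counterexample would be determined, up to scale, by its rod vectors, since $v_0$ and $v_{n+1}$ determine the flat cone at infinity.
\end{TR}

\end{document}
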